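\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\ri}{\mathrm i}
\newcommand{\rp}{\mathrm p}
\newcommand{\rt}{\mathrm t}
\newcommand{\tQ}{\widetilde Q}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Diffusion of subwavelength sound in weakly disordered bubbly crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that sound in the subwavelength band of a two- or three-dimensional bubble crystal is transported by diffusion when the compressibilities of the bubbles have independent fluctuations of small size $W$. In the capacitance model, the diffusion law holds with an explicit tensor and the modes are delocalized, in samples of side up to $\exp(W^{-b})$ for some $b>0$. The mean free path is only of order $W^{-2}$. The fluctuations may have any bounded law, and the results pass to the transmission problem at sufficiently high contrast. The proof attaches an electrical network to the Green matrix and shows that revealing a bubble acts on this network, up to a small error, as the elimination of a vertex.
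\end{abstract}

\noindent{\footnotesize Mathematics Subject Classification: 35J05, 47B80, 60G42, 82B44.}

\noindent{\footnotesize Keywords: Minnaert resonance, capacitance matrix, random media, wave diffusion, localization length.}

\section{Introduction}

A gas bubble in a liquid resonates at a wavelength much larger than its diameter \cite{Minnaert}. Ammari, Fitzpatrick, Lee, Yu and Zhang \cite{AFLYZ} showed that in a periodic array this resonance broadens into a band, described by the quasi-periodic capacity of the bubble, and that a gap opens above the band. They point to crystals made of unequal bubbles as a further goal. A small variation of the material from bubble to bubble cannot close the gap, by the min--max principle. It does destroy Bloch theory, and the basic question is whether the band still carries sound.

For fluctuations of relative size $W$, physics predicts a mean free path of order $W^{-2}$ and diffusion on larger scales. In three dimensions diffusion should continue for ever, and in two dimensions up to a localization length of order $\exp(cW^{-2})$ \cite{AALR}. The rigorous theory for resonators has dealt mostly with the opposite behaviour, localization \cite{FK,ADH}. Recently Ammari, Fu, Jing, Qiu and Uhlmann \cite{AFJQU} proved localization for the capacitance model with random compressibilities near the upper edge of the band. In the interior of the band they obtain a lower bound of order $W^{-1}$ on the extent of the modes, and they leave delocalization open.

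The same question has a long history for the Anderson model with coupling $W$. Erd\H{o}s, Salmhofer and Yau \cite{ESY} and Black, Drogin and Hern\'andez \cite{BDH} derived diffusion up to times $W^{-2-\epsilon}$ for a small $\epsilon>0$. Much longer scales have been reached for random band matrices \cite{YY,DYYY}. Two recent preprints treat the nearest-neighbour model with uniformly distributed potential. They report absolutely continuous spectrum on an interval at weak disorder in dimensions $d\ge3$ \cite{OAI3}, and pure point spectrum in dimension two \cite{OAI2}. These statements concern the spectral type and do not give a diffusion law. We do not use them, and we have not compared their methods with ours.

In this paper we prove the diffusion law for the bubble crystal on scales exponentially large in a power of $1/W$. Let $G$ be the Green matrix of the capacitance model at the spectral parameter $E+\ri\eta$, in a periodic sample of side $L\le\exp(W^{-b})$. Theorem~\ref{thm:main} states that, with overwhelming probability, the intensity matrix satisfies
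\[
\eta\,\big(|G_{xy}|^2\big)_{x,y}\;\approx\;\pi\nu(E)\,\frac{2\eta}{2\eta+\cD(q)}
\qquad\text{in operator norm}.
\]
Here $\nu$ is the density of states of the perfect crystal, and the right-hand side is the Fourier multiplier of a diffusion with an explicit tensor $\cD$. The parameter $\eta\ll W^2$ may be as small as $W^{-\theta}L^{-d}$ for any fixed $\theta>0$, which is almost the mean spacing of the eigenvalues. It follows that every mode is spread over at least $cW^\theta L^d$ bubbles.

For disks and balls the result covers the whole band except finitely many energies. It holds for every bounded law, including a random mixture of two gases. The geometry enters only through the band function, so the proof applies also to the Anderson model. To our knowledge, diffusion on these scales is new for both models. In dimension two the range of $L$ has the predicted form, apart from the value of $b$.

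The proof starts from an absorbing periodic medium and reveals the bubbles one at a time, in random order. At each stage the Green matrix defines an electrical network on the absorbers. By conservation of energy, revealing a bubble changes this network by a star--mesh transformation, plus a centred fluctuation, plus an error that is small \emph{relative to the energy of the network}. These errors accumulate only logarithmically in the volume. Several ingredients come from elsewhere. Trading absorption for randomness along a martingale is the idea of the flow method \cite{vSW,YY}. Absorbers that re-emit incoherently are B\"uttiker's probes \cite{But}. The control of a randomized Gaussian elimination by a matrix martingale is due to Kyng and Sachdeva \cite{KS}.

Section~\ref{sec:form} sets up the problem and records the facts needed about the perfect crystal. Section~\ref{sec:main} proves the diffusion law and its consequences, and Section~\ref{sec:concl} says what remains open. Appendix~\ref{app:per} contains the estimates for the perfect crystal. Appendix~\ref{app:red} compares the transmission problem with the capacitance model.

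\section{Problem formulation and preliminary results}\label{sec:form}

Let $d\in\{2,3\}$ and $Y=(-1/2,1/2)^d$. Let $D\Subset Y$ be a simply connected $C^2$ domain such that $Y\setminus\overline D$ is connected. The bubbles $D_n=D+n$, $n\in\Lambda=(\Z/L\Z)^d$, lie in the torus $(\R/L\Z)^d$. The rest of the torus, $\Omega$, is filled with a liquid of unit density and bulk modulus. The bubble $D_n$ has density $\delta$ and bulk modulus $\delta v_b^2/M_n$, where
\[
M_n=1+W\zeta_n .
\]
The $\zeta_n$ are independent, identically distributed and bounded, with mean $0$ and variance $1$. Write the squared frequency as $\omega^2=\delta v_b^2z$. The pressure $u\in H^1$ generated by sources $g_n$ in the bubbles satisfies, for all $v\in H^1$,
\begin{equation}\label{eq:pde}
\int_\Omega\big(\nabla u\cdot\nabla v-\delta v_b^2z\,uv\big)
+\sum_n\int_{D_n}\big(\delta^{-1}\nabla u\cdot\nabla v-zM_nuv\big)=\sum_ng_n\int_{D_n}v .
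\end{equation}

For $\phi\in\mathbb C^\Lambda$, let $U_\phi$ be equal to $\phi_n$ on $D_n$ and harmonic in $\Omega$. The capacitance matrix $\cC$ is defined by $\sum_n(\cC\phi)_n\phi'_n=|D|^{-1}\int\nabla U_\phi\cdot\nabla U_{\phi'}$. It is the Fourier multiplier whose symbol is the band function of \cite{AFLYZ},
\[
\cE(\alpha)=\frac{\mathrm{Cap}_{D,\alpha}}{|D|}
=\frac1{|D|}\min\Big\{\int_Y|\nabla u|^2:\ u\ \text{is $\alpha$-quasi-periodic},\ u=1\text{ on }D\Big\}.
\]
As $\delta\to0$, problem \eqref{eq:pde} reduces to the capacitance model $(\cC-zM)\phi=g$, with $M=\operatorname{diag}(M_n)$. We study
\[
G(z)=(\cC-zM)^{-1},\qquad T(z)_{xy}=|G(z)_{xy}|^2,\qquad z=E+\ri\eta .
\]

Let $F_E=\{\alpha\in(\R/2\pi\Z)^d:\cE(\alpha)=E\}$. We call $E$ \emph{admissible} if $F_E$ is nonempty, $\nabla\cE\ne0$ on $F_E$, and $F_E\cap(F_E+q)$ has zero surface measure for every $q\ne0$.

\begin{lem}\label{lem:adm}
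The function $\cE$ is even and real-analytic. For every shape $D$, all sufficiently small $E>0$ are admissible. If $D$ is invariant under reflections and permutations of the coordinates, then all but finitely many $E\in(0,\max\cE)$ are admissible.
\end{lem}

Fix a compact set $I$ of admissible energies and a number $\theta\in(0,1)$. Throughout, $W$ is sufficiently small and
\begin{equation}\label{eq:range}
E\in I,\qquad W^{-3}\le L\le\exp(W^{-b}),\qquad W^{-\theta}L^{-d}\le\eta\le W^2,
\end{equation}
where $b>0$ is chosen below. The constants $c,C$, and those implicit in $O(\cdot)$ and $\asymp$, depend only on $D$, $v_b$, $I$, $\theta$ and the bound on $\zeta_n$. We write $|\cdot|_p$ for unweighted $\ell^p$ norms and $\|\cdot\|$ for the operator norm on $\ell^2$. The Fourier transform on $\Lambda$ is unitary, and its variable $q$ is taken in $[-\pi,\pi)^d$.

Put $\lambda=EW\asymp W$, and let $d\varsigma_E=(2\pi)^{-d}|\nabla\cE|^{-1}dS$ on $F_E$. The density of states and the diffusion tensor are
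\begin{equation}\label{eq:D}
\nu=\int_{F_E}d\varsigma_E,\qquad
\cD(q)=\frac1{2\pi\lambda^2\nu^2}\int_{F_E}(q\cdot\nabla\cE)^2\,d\varsigma_E .
\end{equation}
The absorbing periodic medium from which we start is described by
\[
m=\int\frac{(2\pi)^{-d}\,d\alpha}{\cE(\alpha)-E-\ri0},\qquad
\gamma_0=\lambda^2\Im m=\pi\nu\lambda^2,\qquad G^0=(\cC-z-\lambda^2m)^{-1}.
\]
Set
\[
\mu=\Im G^0_{00},\qquad p(q)=\frac{\gamma_0+\eta}{\mu}\sum_{x\in\Lambda}|G^0_{0x}|^2\cos(q\cdot x).
\]
The resolvent identity gives $p(0)=1$.

\begin{lem}\label{lem:per}
There is $s>0$, depending only on $D$ and $I$, such that the following hold.
\begin{enumerate}
\item[(i)] $|G^0_{xy}|\le C(1+|x-y|)^{-s}$, \ $G^0_{00}=m+O(\lambda^2)$, \ and $\sum_y(G^0_{xy})^2=O(1)$.
\item[(ii)] $1-p(q)\asymp\min(1,|q|^2/\lambda^4)$. For every $\varepsilon>0$ there is $K_\varepsilon$ such that $|p(q)|\le\varepsilon$ for $|q|\ge K_\varepsilon\lambda^2$, once $W$ is small enough.
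\item[(iii)] $\cD(q)\asymp|q|^2/\lambda^2$ and $\gamma_0(1-p(q))=\frac12\cD(q)\big(1+O(\lambda^2+\eta/\lambda^2+|q|^2/\lambda^4)\big)$.
\end{enumerate}
\end{lem}

Both lemmas are proved in Appendix~\ref{app:per}. We now fix
\[
\beta=\tfrac15\min(\theta,s/d),\qquad b=\beta/100,\qquad
\kappa=\lambda^\beta,\qquad \ell=W^{-b},\qquad R=\lambda^{-1/d}.
\]
Thus $\log|\Lambda|\le d\ell$ and $\ell\asymp\kappa^{-1/100}$. Moreover,
\begin{equation}\label{eq:par}
\lambda^2R^d=\lambda\le\kappa^5,\qquad
\frac1{|\Lambda|\eta}+\lambda^2\log L\le\kappa^4,\qquad
|G^0_{xy}|\le\kappa^2\ \text{ if }|x-y|>R .
\end{equation}

Our probabilistic tool is the matrix form of Freedman's inequality \cite{Tropp}. Let $(Y_n)$ be a martingale of real symmetric $N\times N$ matrices with $Y_0=0$. Suppose that its increments have norm at most $B$, and that the sum of the conditional expectations of their squares has norm at most $v$. Then
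\begin{equation}\label{eq:freed}
\mathbb P\Big(\max_n\|Y_n\|\ge t\Big)\le2N\exp\Big(-\frac{t^2}{2v+2Bt/3}\Big).
\end{equation}
For complex scalar martingales we apply this to the real and imaginary parts.

\section{Diffusion in the subwavelength band}\label{sec:main}

We fix $z$ and $L$ as in \eqref{eq:range}. A \emph{state} consists of a set $A\subset\Lambda$ of hidden bubbles, the values $\zeta_x$ for $x\notin A$, and self-energies $\sigma_j$, $j\in A$, with $\Im\sigma_j>0$. Its Green matrix is
\[
G=(\cC-z-\Sigma)^{-1},
\]
where $\Sigma$ is diagonal, with entries $\sigma_j$ on $A$ and $\lambda\zeta_x$ off $A$. In the initial state $A=\Lambda$ and $\sigma_j=\lambda^2m$, so that $G=G^0$. When $A=\emptyset$ we have $G=(\cC-EM-\ri\eta)^{-1}$.

\subsection{The network of a state}

Attach to each $j\in A$ a vertex of weight $\gamma_j=\Im\sigma_j$, called a \emph{probe}. Attach to each site of $\Lambda$ a vertex of weight $\eta$, called a \emph{terminal}. The letters $a,a'$ run over all vertices, and $\gamma_a$ is the weight of $a$. In a matrix index or a distance, a vertex stands for its site.

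The matrix $G$ is symmetric, and the resolvent identity gives the Ward identity
\begin{equation}\label{eq:ward}
\Im G_{xy}=\sum_a\overline{G_{xa}}\,\gamma_a\,G_{ay}.
\end{equation}
For a function $h$ on the vertices, put $\|h\|_\gamma^2=\sum_a\gamma_a|h_a|^2$ and $(G\gamma h)_x=\sum_aG_{xa}\gamma_ah_a$. By \eqref{eq:ward},
\[
\|G\gamma h\|_\gamma^2=\Im\sum_a\gamma_a\overline{h_a}(G\gamma h)_a\le\|h\|_\gamma\|G\gamma h\|_\gamma .
\]
Hence
\begin{equation}\label{eq:contr}
\|G\gamma h\|_\gamma\le\|h\|_\gamma,\qquad |(G\gamma h)_x|\le(\Im G_{xx})^{1/2}\|h\|_\gamma ,
\end{equation}
and the same bounds hold with $\overline G$ in place of $G$.

For real functions $f,g$ on the vertices and a vertex $j$, define
\begin{align*}
Q(f)&=\frac12\sum_{a,a'}\gamma_a\gamma_{a'}|G_{aa'}|^2(f_a-f_{a'})^2,\\
S_j(f)&=\sum_a\gamma_a|G_{aj}|^2(f_a-f_j)^2,\qquad
J_j(f)=\sum_a\gamma_a|G_{aj}|^2(f_a-f_j),\\
\Psi_j(f,g)&=\sum_{a,a'}\gamma_a\gamma_{a'}\overline{G_{aa'}}\,G_{aj}G_{ja'}(f_a-f_{a'})(g_a-g_{a'}).
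\end{align*}
Thus $Q$ is the energy of an electrical network, and $\sum_j\gamma_jS_j=2Q$. The form $\Psi_j$ describes the response of $Q$ to a perturbation at $j$. The following cancellation is the basis of the proof.

\begin{lem}\label{lem:psi}
Let $t\in\R$ and $h_a=(f_a-t)G_{aj}$. Then
\[
\Psi_j(f,g)=2\sum_a\gamma_ag_aG_{aj}w_a,\qquad w_a=(f_a-t)\Im G_{aj}-(\overline G\gamma h)_a .
\]
In particular $\|w\|_\gamma\le2\|h\|_\gamma$ and $|\Psi_j(f,f)|\le4\sum_a\gamma_a|G_{aj}|^2(f_a-t)^2$.
\end{lem}

\begin{proof}
By symmetry in $a$ and $a'$,
\[
\Psi_j(f,g)=2\sum_a\gamma_ag_aG_{aj}\sum_{a'}\overline{G_{aa'}}\gamma_{a'}G_{a'j}(f_a-f_{a'}).
\]
Write $f_a-f_{a'}=(f_a-t)-(f_{a'}-t)$ and use \eqref{eq:ward}. The bound on $w$ follows from \eqref{eq:contr}. For the last claim take $g=f-t$.
\end{proof}

From now on $f=(f^\rp,f^\rt)$ is a function on the probes and terminals of the initial state, restricted to the remaining vertices when necessary. The initial energy is
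\begin{equation}\label{eq:Q0}
Q_0(f)=\mu\sum_q\Big(\gamma_0|\hat f^\rp|^2+\eta|\hat f^\rt|^2-\frac{p(q)}{\gamma_0+\eta}\,|\gamma_0\hat f^\rp+\eta\hat f^\rt|^2\Big).
\end{equation}
We measure errors against the positive definite form
\[
\cN(f)=\sum_qn(q)|\hat f^\rp(q)|^2+\eta|f^\rt|_2^2,\qquad n(q)=\eta+\min(\lambda^2,|q|^2/\lambda^2).
\]
Lemma~\ref{lem:per}(ii) gives $Q_0(f^\rp,0)\asymp\cN(f^\rp,0)$. Also $Q_0(0,f^\rt)\le C\eta|f^\rt|_2^2$. Since $Q_0^{1/2}$ is a seminorm,
\begin{equation}\label{eq:equiv}
Q_0(f)\le C\cN(f),\qquad \cN(f)\le C\big(Q_0(f)+\eta|f^\rt|_2^2\big).
\end{equation}
Because $d\ge2$, we have $|\Lambda|^{-1}\sum_{q\ne0}|q|^{-2}\le C\log L$. So by \eqref{eq:par}, for every fixed $K_0$,
\begin{equation}\label{eq:green}
\frac1{|\Lambda|}\sum_{|q|\le K_0\lambda^2}\frac1{n(q)}\le C_{K_0}\kappa^4 .
\end{equation}

Let $f^\flat$ be the part of $f^\rp$ with frequencies $|q|\le\lambda^2$. Regard it as a function on all vertices, with the same value at the probe and at the terminal of a site, and put $f^\sharp=f-f^\flat$. The definition of $\cN$, the Cauchy--Schwarz inequality and \eqref{eq:green} give
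\begin{equation}\label{eq:split}
\lambda^2|f^{\sharp,\rp}|_2^2+\eta|f^{\sharp,\rt}|_2^2\le C\cN(f),\qquad
|f^\flat|_\infty^2\le C\kappa^4\cN(f),\qquad |\nabla f^\flat|_2^2\le C\lambda^2\cN(f),
\end{equation}
where $\nabla$ is the lattice gradient.

To \emph{reveal} $j\in A$ means to replace $\sigma_j$ by $\lambda\zeta_j$ and to delete the probe $j$. For a state obtained from the initial one by revealing bubbles and changing self-energies, put
\[
\tQ=Q+\lambda^2\sum_{j\notin A}J_j^2 ,
\]
where each $J_j$ is computed just before $j$ is revealed. The linear form $J_j$ involves only vertices present at that moment, and its coefficient of $f_j$ is nonzero. We can therefore solve the equations $J_j(f)=0$ in reverse order, and obtain
\begin{equation}\label{eq:schur}
Q(f)=\min\{\tQ(f'):\ f'=f\text{ on the remaining vertices}\}.
\end{equation}

We monitor three further quantities. For $x\in\Lambda$ and $j\in A$, let
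\[
e_j=G_{jj}-\frac{\sigma_j}{\lambda^2},\qquad
\Xi_x=\lambda^2\sum_{j\in A}|G_{xj}|^4,\qquad
k_x=\sum_{j\in A}K_{xj},\quad\text{where }K_{xj}=\lambda^2G_{xj}^2 .
\]
A state is called \emph{good} if
\begin{equation}\label{eq:good}
\max_{x,y}|G_{xy}-G^0_{xy}|\le\kappa,\quad |e|_\infty\le\kappa^{6/5},\quad |\Xi|_\infty\le\kappa^{5/2},\quad |k|_\infty\le\tfrac14,\quad |\tQ-Q_0|\le\kappa^{1/2}\cN .
\end{equation}
By Lemma~\ref{lem:per}(i), \eqref{eq:par} and \eqref{eq:ward}, the initial state is good, with $e,k=O(\lambda^2)$ and $\Xi=O(\kappa^4)$.

In a good state,
\begin{equation}\label{eq:basic}
\begin{gathered}
|G_{xy}|\le C,\qquad |G_{xy}|\le C\kappa\ \text{ if }|x-y|>R,\\
\gamma_j=\gamma_0(1+O(\kappa))\ \text{ for }j\in A,\qquad \Im G_{xx}=\Im m+O(\kappa).
\end{gathered}
\end{equation}
The vertices within distance $R$ of a site have total weight $O(\lambda)$. Treating these vertices and the others separately, we get from \eqref{eq:ward} and \eqref{eq:contr}
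\begin{equation}\label{eq:rows}
\sum_{j\in A}|K_{xj}|\le1+C\kappa,\qquad
\sum_a\gamma_a|G_{xa}|^6\le C\kappa^4,\qquad
\sum_a\gamma_a|G_{xa}|^2|(G\gamma h)_a|^2\le C\kappa^2\|h\|_\gamma^2 .
\end{equation}
The last bound also holds for $\overline G\gamma h$. Finally, $Q\le\tQ\le C\cN$, so
\begin{equation}\label{eq:stars}
\lambda^2\sum_{j\in A}S_j(f)\le C\cN(f).
\end{equation}

\subsection{Revealing one bubble}

Starting from a good state, choose $j$ uniformly in $A$ and reveal it. Write $\tau=1/|A|$, let $\Delta$ denote the resulting increment, and let $\EE$ be the expectation over $j$ and $\zeta_j$. Quadratic forms are identified with symmetric matrices.

\begin{lem}\label{lem:step}
Put $X=\cN^{-1/2}(\Delta\tQ)\cN^{-1/2}$. Then
\[
\begin{array}{llll}
\text{(i)}&|\EE\Delta G_{xy}|\le C\tau(|e|_\infty+\lambda),&\EE|\Delta G_{xy}|^2\le C\tau\kappa^{5/2},&|\Delta G_{xy}|\le C\lambda;\\[3pt]
\text{(ii)}&\|\EE X\|\le C\tau\kappa,&\|\EE X^2\|\le C\tau\kappa^2,&\|X\|\le C\kappa;\\[3pt]
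\text{(iii)}&\EE\Delta\Xi_x\le C\tau\kappa^3,&\EE|\Delta\Xi_x|^2\le C\tau\kappa^6,&|\Delta\Xi_x|\le C\lambda;\\[3pt]
\text{(iv)}&\EE\Delta k_x=\tau(Kk-k)_x+O(\tau\kappa),&\EE|\Delta k_x|^2\le C\tau\kappa^2,&|\Delta k_x|\le C\lambda .
\end{array}
\]
\end{lem}

\begin{proof}
The rank-one perturbation formula gives
\[
\Delta G_{xy}=\xi\,G_{xj}G_{jy},\qquad \xi=\frac{\lambda\zeta_j-\sigma_j}{1-(\lambda\zeta_j-\sigma_j)G_{jj}}
=\lambda\zeta_j-\sigma_j+\lambda^2\zeta_j^2G_{jj}+O(\lambda^3).
\]
Thus $|\xi|\le C\lambda$. Averaging over $\zeta_j$ only, we have
\begin{equation}\label{eq:xi}
\EE_\zeta\,\xi=\lambda^2e_j+O(\lambda^3),\qquad
\EE_\zeta\,\xi^2=\lambda^2+O(\lambda^3),\qquad \EE_\zeta|\xi|^2=\lambda^2+O(\lambda^3).
\end{equation}
Claim (i) follows from \eqref{eq:xi}, the first bound in \eqref{eq:rows} and the bound on $\Xi$.

\medskip\noindent\emph{Proof of (ii).}
Put $d_j=\Im G_{jj}$. By \eqref{eq:ward},
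\[
P_j(f):=\frac12\sum_{a,a'}\gamma_a\gamma_{a'}|G_{aj}|^2|G_{a'j}|^2(f_a-f_{a'})^2=d_jS_j(f)-J_j(f)^2 .
\]
Replacing $G$ by $G+\Delta G$ adds $\Re(\xi\Psi_j)+|\xi|^2P_j$ to $Q$. Deleting the probe $j$ then subtracts $\gamma_j|1+\xi G_{jj}|^2S_j$. Therefore
\begin{equation}\label{eq:dQ}
\Delta\tQ=\Re(\xi\Psi_j)+(|\xi|^2-\lambda^2)P_j+\big(\lambda^2d_j-\gamma_j|1+\xi G_{jj}|^2\big)S_j .
\end{equation}
The last coefficient equals $\lambda^2\Im e_j+O(\lambda^3)=O(\lambda^2\kappa)$. We have $0\le P_j\le CS_j$, and $|\Psi_j|\le4S_j$ by Lemma~\ref{lem:psi} with $t=f_j$. So \eqref{eq:xi} yields $|\EE_\zeta\Delta\tQ|\le C\lambda^2\kappa S_j$. The bound on $\EE X$ now follows from \eqref{eq:stars}.

By \eqref{eq:split}, $\sum_a\gamma_a|G_{aj}|^2f_a^2\le C\cN(f)$ and $f_j^2\le C\lambda^{-2}\cN(f)$. Using Lemma~\ref{lem:psi} with $t=0$, we obtain
\begin{equation}\label{eq:hardy}
|\Psi_j|\le C\cN,\qquad P_j\le C\cN,\qquad S_j\le C\lambda^{-2}\cN .
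\end{equation}
Together with \eqref{eq:dQ}, this gives $\|X\|\le C\kappa$.

For the variance, note that $|X\cN^{1/2}f|_2$ is the supremum of the bilinear form $\Delta\tQ(f,g)$ over $\cN(g)\le1$. Fix such a $g$. By Cauchy--Schwarz and \eqref{eq:hardy}, the last two terms of \eqref{eq:dQ} contribute at most $C\lambda\kappa S_j(f)^{1/2}$. For the first term, apply Lemma~\ref{lem:psi} with $t=f_j$, so that $\|h\|_\gamma^2=S_j(f)$, and split $g=g^\flat+g^\sharp$. By \eqref{eq:split} and \eqref{eq:rows},
\begin{align*}
|\Psi_j(f,g^\flat)|^2&\le C\kappa^4S_j(f),\\
|\Psi_j(f,g^\sharp)|^2&\le C\sum_a\gamma_a|G_{aj}|^2|w_a|^2
\le C\sum_a\gamma_a|G_{aj}|^2|h_a|^2+C\kappa^2S_j(f)\\
&\le C\kappa^2S_j(f)+C\sum_{|a-j|\le R}\gamma_a(f_a-f_j)^2 .
\end{align*}
Splitting $f$ in the same way and using \eqref{eq:split} once more,
\[
\lambda^2\sum_{j\in A}\sum_{|a-j|\le R}\gamma_a(f_a-f_j)^2
\le C\lambda^2R^d\|f^\sharp\|_\gamma^2+C\lambda^4R^{d+2}|\nabla f^\flat|_2^2\le C\lambda\,\cN(f).
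\]
With \eqref{eq:stars}, these estimates give $\EE|X\cN^{1/2}f|_2^2\le C\tau\kappa^2\cN(f)$, as required.

\medskip\noindent\emph{Proof of (iii).}
Put $r_j=|G_{xj}|^2$ for $j\in A$ and $r_j=0$ otherwise. Then $\Xi_x=\lambda^2|r|_2^2$ and $|r|_1\le C\lambda^{-2}$. Expanding the fourth power,
\begin{equation}\label{eq:dXi}
\Delta\Xi_x=-\lambda^2r_j^2(1+O(\lambda))+4\Re(\xi G_{xj}w'_j)
+O\Big(\lambda^4r_j\sum_{l\in A}|G_{jl}|^2r_l+\lambda^4r_j\Big),
\end{equation}
where $w'_j=\lambda^2\sum_{l\in A}G_{jl}\,r_l\,\overline{G_{xl}}$. By the second bound in \eqref{eq:rows}, $w'=G\gamma h$ with $\|h\|_\gamma\le C\kappa^2$. The first and last terms of \eqref{eq:dXi} are $O(\lambda^2r_j)$. The bounds on $|\Delta\Xi_x|$ and $\EE|\Delta\Xi_x|^2$ thus follow from \eqref{eq:contr} and the last bound in \eqref{eq:rows}. For the mean, \eqref{eq:xi} and \eqref{eq:contr} give
\begin{equation}\label{eq:meanXi}
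\tau^{-1}\EE\Delta\Xi_x\le-\tfrac12\Xi_x+C\kappa^3+CB,\qquad B=\sum_{j,l\in A}\gamma_j\gamma_l\,r_j|G_{jl}|^2r_l .
\end{equation}

We estimate $B$ by means of the network. Let $f=r$ on the remaining probes and $f=0$ on the terminals. Extend $f$ to the deleted probes so that $\tQ(f)=Q(f)$, using \eqref{eq:schur}. By \eqref{eq:ward}, \eqref{eq:good} and \eqref{eq:equiv},
\[
B=\sum_{j\in A}\gamma_j\Im G_{jj}\,r_j^2-Q(f)\le(1+C\kappa)\gamma_0\mu|r|_2^2-(1-C\kappa^{1/2})Q_0(f).
\]
Put $\tilde p=\gamma_0p/(\gamma_0+\eta)$, so that $Q_0(f)=\gamma_0\mu\sum_q(1-\tilde p)|\hat f^\rp|^2$ and $1-\tilde p\asymp n/\lambda^2$. We have
\[
(1-\tilde p)|\hat f^\rp|^2\ge2\Re\big(\overline{\hat r}\hat f^\rp\big)-\frac{|\hat r|^2}{1-\tilde p},
\qquad \sum_xr_xf_x^\rp=|r|_2^2 .
\]
It follows that
\[
Q_0(f)\ge\gamma_0\mu\Big(|r|_2^2-\sum_q\frac{\tilde p}{1-\tilde p}|\hat r|^2\Big).
\]
Let $\varepsilon<1/2$. By Lemma~\ref{lem:per}(ii), the frequencies $|q|\ge K_\varepsilon\lambda^2$ contribute at most $2\varepsilon|r|_2^2$ to the last sum. The others contribute at most $C_\varepsilon\lambda^{-2}\kappa^4$, by \eqref{eq:green} and the bound $|\hat r|^2\le C\lambda^{-4}/|\Lambda|$. Hence
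\[
B\le C(\varepsilon+\kappa^{1/2})\,\Xi_x+C_\varepsilon\kappa^4,
\]
with $C$ independent of $\varepsilon$. For a fixed small $\varepsilon$, the first term is absorbed by $-\frac12\Xi_x$ in \eqref{eq:meanXi}. This proves (iii).

\medskip\noindent\emph{Proof of (iv).}
We have exactly
\[
\Delta k_x=-(1+\xi G_{jj})^2K_{xj}+2\xi G_{xj}w''_j+\xi^2G_{xj}^2k_j,\qquad
w''_j=\lambda^2\sum_{l\in A}G_{jl}G_{xl}.
\]
Here $w''=G\gamma h$ with $\|h\|_\gamma\le C$. The three claims follow from \eqref{eq:xi}, \eqref{eq:contr} and \eqref{eq:rows}.
\end{proof}

\subsection{Updating the self-energies}

Lemma~\ref{lem:step}(i) allows the mismatch $e$ to grow by a constant factor each time a fixed fraction of the hidden bubbles is revealed. To prevent this growth from compounding, we correct the self-energies from time to time. We first estimate the effect of a small correction.

\begin{lem}\label{lem:pert}
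In a good state, let $|\psi_a|\le\varepsilon\le\kappa$ for every vertex $a$. Add $\psi_a\gamma_a$ to $\Sigma$ at the site of $a$, and multiply the weight of $a$ by $1+\Im\psi_a$. Then $G_{xy}$ changes by
\begin{equation}\label{eq:lin}
\sum_aG_{xa}\psi_a\gamma_aG_{ay}+O(\varepsilon^2)=O(\varepsilon),
\end{equation}
and $Q(f)$ changes by $O(\varepsilon)Q(f)$. If $\psi$ vanishes on the terminals, then $\Xi_x$ changes by $O(\varepsilon\kappa^2)$ and $k_x$ by $O(\varepsilon)$.
\end{lem}

\begin{proof}
Interpolate with $t\psi$, $0\le t\le1$. The weights stay comparable to the original weights $\gamma_a$, and \eqref{eq:ward}, \eqref{eq:contr} and Lemma~\ref{lem:psi} hold for each $t$. Expand the resolvent to second order, with the perturbed resolvent in the middle of the remainder. Bounding the outer factors by \eqref{eq:ward} and the middle one by \eqref{eq:contr} gives \eqref{eq:lin}. In particular \eqref{eq:basic} and \eqref{eq:rows} hold along the path. Next,
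\[
\frac{dQ}{dt}=\sum_a\gamma_a\big(\Re(\psi_a\Psi_a)+\Im\psi_a\,S_a\big),
\]
which is $O(\varepsilon)Q$ by Lemma~\ref{lem:psi}. If $\psi$ vanishes on the terminals, then
\[
\frac{d\Xi_x}{dt}=4\Re\sum_{j\in A}\psi_j\gamma_jG_{xj}w'_j,\qquad
\frac{dk_x}{dt}=2\sum_{j\in A}\psi_j\gamma_jG_{xj}w''_j ,
\]
with $w'$ and $w''$ as in the previous proof. These derivatives are $O(\varepsilon\kappa^2)$ and $O(\varepsilon)$ by \eqref{eq:contr}.
\end{proof}

In the next lemma $K$ is restricted to $A\times A$.

\begin{lem}\label{lem:update}
In a good state, $1-K$ is invertible, and its inverse has norm at most $C\ell$ on $\ell^\infty(A)$. After the \emph{update}
\[
\sigma\longmapsto\sigma+\lambda^2(1-K)^{-1}e
\]
one has $|e|_\infty\le\kappa^2$. The update changes $G_{xy}$ and $k_x$ by $O(\ell\kappa^{6/5})$, $\Xi_x$ by $O(\kappa^3)$, and $\tQ$ by at most $C\kappa\cN$.
\end{lem}

\begin{proof}
For real $f$ on $A$ put $H(f)=\frac12\sum_{j,l}|K_{jl}|(f_j-f_l)^2$. The Hermitian part of $K$ is the real symmetric matrix $\Re K$. Since its row sums are $\Re k_j$,
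\[
\langle f,(1-\Re K)f\rangle=\sum_j(1-\Re k_j)f_j^2+\frac12\sum_{j,l}\Re K_{jl}\,(f_j-f_l)^2\ge\tfrac34|f|_2^2-H(f).
\]
On the other hand, $|K_{jl}|-\Re K_{jl}=2\lambda^2(\Im G_{jl})^2$. This matrix is positive semidefinite, by \eqref{eq:ward} and the Schur product theorem. So the first bound in \eqref{eq:rows} gives
\[
\langle f,(1-\Re K)f\rangle\ge|f|_2^2-\sum_{j,l}|K_{jl}|f_jf_l\ge H(f)-C\kappa|f|_2^2 .
\]
Adding the two inequalities, we get $1-\Re K\ge1/4$. The norm of $\exp(-t(1-K))$ on $\ell^\infty$ is therefore at most
\[
\min\big(\exp(C\kappa t),\ |\Lambda|^{1/2}\exp(-t/4)\big).
\]
Since $\log|\Lambda|\le d\ell$ and $\kappa\ell\le1$, integration over $t>0$ gives the bound on the inverse.

Now apply Lemma~\ref{lem:pert} with $\varepsilon=C\ell\kappa^{6/5}$. By \eqref{eq:lin}, the new mismatch is
\[
e+K(1-K)^{-1}e-(1-K)^{-1}e+O(\varepsilon^2)=O(\varepsilon^2).
\]
The other claims follow directly from that lemma.
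\end{proof}

\subsection{The diffusion law}

Start from the initial state and reveal the bubbles in uniformly random order, independent of the $\zeta_x$. Perform an update whenever the sum of the numbers $\tau$ since the previous update reaches $1$. Stop if a state is not good. The sum of all the numbers $\tau$ is at most $1+\log|\Lambda|\le C\ell$, so there are at most $C\ell$ updates.

\begin{lem}\label{lem:run}
With probability at least $1-\exp(-c\ell^2)$, all the states are good, including the last one, in which $A=\emptyset$.
\end{lem}

\begin{proof}
For each of $G_{xy}$, $\cN^{-1/2}\tQ\cN^{-1/2}$, $\Xi_x$ and $k_x$, sum the centred increments over the revealing steps, including the step at which the process stops. This gives a martingale. By Lemma~\ref{lem:step} and \eqref{eq:freed}, these martingales stay bounded by
\[
\kappa^{5/4}\ell^2,\qquad \kappa\ell^2,\qquad \kappa^3\ell^2,\qquad \kappa\ell^2,
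\]
respectively, except on an event of probability $C|\Lambda|^2\exp(-c\ell^2)$. The factor $C|\Lambda|^2$ is absorbed by decreasing $c$. We show that outside this event every state that is reached is good.

Adding the martingale, the conditional means and the effects of the updates, we obtain
\[
|G_{xy}-G^0_{xy}|\le C\kappa^{6/5}\ell^2,\qquad |\tQ-Q_0|\le C\kappa\ell^2\cN,\qquad \Xi_x\le C\kappa^3\ell^2 .
\]

Between two updates, $e_j$ changes only through $G_{jj}$, and the numbers $\tau$ add up to at most $2$. At the beginning of such a period $|e|_\infty\le\kappa^2$. Lemma~\ref{lem:step}(i) and the discrete Gronwall inequality give $|e|_\infty\le C\kappa^{5/4}\ell^2$ throughout the period.

Finally write $k=k'+k''$, where $k''$ is the martingale plus the accumulated effect of the updates. Then $|k''|_\infty\le C\kappa\ell^2$, and $k'=O(\lambda^2)$ initially. In a revealing step, $k'$ is replaced by
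\[
(1-\tau)k'+\tau Kk'+O(\tau\kappa\ell^2).
\]
By the first bound in \eqref{eq:rows}, $|k'|_\infty$ increases by at most $C\tau\kappa\ell^2$. Hence $|k|_\infty\le C\kappa\ell^3$.

Since $\ell\asymp\kappa^{-1/100}$, all five bounds are stronger than those in \eqref{eq:good} when $W$ is small.
\end{proof}

We can now state the main result.

\begin{thm}\label{thm:main}
Let $I$ be a compact set of admissible energies and let $\theta\in(0,1)$. There are $b,c,C,W_0>0$ with the following property. Let $W\le W_0$ and $W^{-3}\le L\le\exp(W^{-b})$. Then, with probability at least $1-\exp(-cW^{-2b})$,
\begin{gather}
\max_{x,y}|G(z)_{xy}-G^0_{xy}|\le CW^b,\label{eq:local}\\
\Big\|\eta\,T(z)-\pi\nu\,\frac{2\eta}{2\eta+\cD}\Big\|\le C\Big(W^b+\frac{\sqrt\eta}{W}\Big),\label{eq:diff}
\end{gather}
simultaneously for all $z=E+\ri\eta$ with $E\in I$ and $W^{-\theta}L^{-d}\le\eta\le W^2$. Here $\cD$ is the Fourier multiplier \eqref{eq:D}.
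\end{thm}

\begin{proof}
First fix $z$ and work on the event of Lemma~\ref{lem:run}. The last state has only terminals. By \eqref{eq:schur}, its energy $Q(f^\rt)$ is the minimum of $\tQ$ over $f^\rp$. Minimizing \eqref{eq:Q0} over $f^\rp$ gives
\[
\mu\eta\sum_q\big(1-\Theta(q)\big)|\hat f^\rt|^2,\qquad \Theta(q)=\frac{\eta\,p(q)}{\eta+\gamma_0(1-p(q))}.
\]
By \eqref{eq:good} and \eqref{eq:equiv}, the two minima differ by at most $C\kappa^{1/2}\eta|f^\rt|_2^2$.

To pass from $(\cC-EM-\ri\eta)^{-1}$ to $G(z)$, apply Lemma~\ref{lem:pert} with $\psi_x=\ri W\zeta_x$. This gives \eqref{eq:local}. It changes $Q$ and the weights by factors $1+O(W)$. By \eqref{eq:ward}, the row sums of $\eta T(z)$ equal $\mu+O(\kappa)$. Hence
\[
Q(f^\rt)=\eta\,\big\langle f^\rt,(\mu-\eta T(z))f^\rt\big\rangle+O(\kappa)\,\eta|f^\rt|_2^2 ,
\]
and therefore $\|\eta T(z)-\mu\Theta\|\le C\kappa^{1/2}$.

Put $\varepsilon=\sqrt\eta/\lambda$. If $|q|^2\le\varepsilon\lambda^4$, Lemma~\ref{lem:per} shows that $\Theta(q)$ and $2\eta/(2\eta+\cD(q))$ differ by $O(\lambda^2+\varepsilon)$. If $|q|^2>\varepsilon\lambda^4$, both are $O(\varepsilon)$. Since $\mu=\pi\nu+O(\lambda^2)$, this proves \eqref{eq:diff}.

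All the matrices in \eqref{eq:local} and \eqref{eq:diff} are Lipschitz in $(E,\eta)$ with constant at most $\exp(C\ell)$. A union bound over a net of $\exp(C\ell)$ points gives the statement for all $z$.
\end{proof}

The multiplier $2\eta/(2\eta+\cD(q))$ is the Fourier transform of the heat kernel with tensor $\cD$, averaged over an exponentially distributed time of mean $1/(2\eta)$. The energy therefore travels a distance of order $(W^2\eta)^{-1/2}$. The law of $T$ is translation invariant, and $\|T\|\le C\eta^{-2}$ on the exceptional event. So \eqref{eq:diff} also gives the mean intensity of a point source:
\[
\eta\sum_x\EE\,|G(z)_{0x}|^2e^{\ri q\cdot x}=\pi\nu\,\frac{2\eta}{2\eta+\cD(q)}+O\Big(W^b+\frac{\sqrt\eta}{W}\Big),
\]
uniformly in $q\in(2\pi/L)\Z^d$.

\subsection{Delocalization and the transmission problem}

On the event of Theorem~\ref{thm:main}, the Ward identity gives $\sum_y|G(z)_{xy}|^2\le C/\eta$. Writing $\phi=G(z)(\cC-zM)\phi$, we deduce that for every $E$ and $\eta$ in the range \eqref{eq:range},
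\begin{equation}\label{eq:quasi}
|(\cC-EM)\phi|_2\le C\eta|\phi|_2\quad\Longrightarrow\quad|\phi|_\infty^2\le C'\eta|\phi|_2^2 .
\end{equation}

\begin{cor}\label{cor:deloc}
(i) On the event of Theorem~\ref{thm:main}, every solution of $\cC\phi=EM\phi$ with $E\in I$ satisfies
\[
|\phi|_\infty^2\le CW^{-\theta}L^{-d}|\phi|_2^2 .
\]
(ii) Let $\cC_\infty$ be the multiplier $\cE$ on $\ell^2(\Z^d)$. With probability at least $1-\exp(-cW^{-2b})$, every $\ell^2$ solution of $\cC_\infty\phi=EM\phi$ with $E\in I$ satisfies
\[
|\phi_x|^2\le C\exp(-W^{-b})\,|\phi|_2^2\qquad\text{for all }|x|\le\tfrac1{10}\exp(W^{-b}).
\]
\end{cor}

\begin{proof}
For (i), take the smallest allowed $\eta$ in \eqref{eq:quasi}. For (ii), take $L=\lfloor\exp(W^{-b})\rfloor$ and $\eta=1/L$, and identify $\Lambda$ with a cube centred at the origin. Let $\chi$ be equal to $1$ for $|x|\le L/8$ and to $0$ for $|x|\ge L/4$, with Lipschitz constant $C/L$. The kernel of $\cC_\infty$ decays exponentially, since $\cE$ is analytic. Hence $|(\cC-EM)\chi\phi|_2\le C\eta|\phi|_2$, and the argument for \eqref{eq:quasi} gives $|\chi\phi|_\infty^2\le C\eta|\phi|_2^2$.
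\end{proof}

For a solution $u$ of \eqref{eq:pde}, let $\phi_n$ be the mean of $u$ on $D_n$. For $\eta>0$, let $G^\delta(z)$ be the matrix of the map $g\mapsto\phi$. It is symmetric, because the form in \eqref{eq:pde} is symmetric.

\begin{cor}\label{cor:pde}
On the event of Theorem~\ref{thm:main} the following hold.
\begin{enumerate}
\item[(i)] If $\delta\le c\eta$, then \eqref{eq:local} and \eqref{eq:diff} hold for $G^\delta(z)$ and its intensity matrix, with an additional error $C\delta/\eta$.
\item[(ii)] If $\delta\le W^2$, every eigenmode of \eqref{eq:pde} with $z\in I$ satisfies $|\phi|_\infty^2\le C(\delta+W^{-\theta}L^{-d})|\phi|_2^2$.
\end{enumerate}
\end{cor}

\begin{proof}
By Lemma~\ref{lem:red} below, $(\cC-zM)\phi=g+g'$ with $|g'|_2\le C\delta(|\phi|_2+|g|_2)$. Taking $g=0$ and $\eta=\max(\delta,W^{-\theta}L^{-d})$ in \eqref{eq:quasi} gives (ii).

For (i), let $g$ be a coordinate vector. We have $\|G(z)\|\le C/\eta$, and the rows and columns of $G(z)$ have norm at most $C\eta^{-1/2}$. Since $\delta\le c\eta$, it follows that $|\phi|_2\le C\eta^{-1/2}$ and $|g'|_2\le C\delta\eta^{-1/2}$. The vector $\phi-G(z)g=G(z)g'$ thus has entries $O(\delta/\eta)$ and norm $O(\delta\eta^{-3/2})$. Consequently
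\[
\eta\sum_x\big||G^\delta_{xy}|^2-|G_{xy}|^2\big|\le C\delta/\eta ,
\]
and the Schur test completes the proof.
\end{proof}

\section{Concluding remarks}\label{sec:concl}

The subwavelength band of a weakly disordered bubble crystal conducts sound diffusively, over distances exponentially larger than the mean free path. Together with the band-edge localization of \cite{AFJQU}, this shows that the interior and the upper edge of the band behave differently on all these scales.

Three limitations should be kept in mind. First, we do not prove absolutely continuous spectrum for the infinite three-dimensional crystal. Our argument keeps every site under control, which is impossible in infinite volume because of rare atypical regions. Second, the exponent $b$ is small, while the predicted exponent in two dimensions is $2$. Third, the diffusion law for the transmission problem requires $\delta\ll\eta$. To remove this condition, or to treat random radii and shapes, one would need a network that follows all the multipoles of each bubble.

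\appendix
\section{Estimates for the perfect crystal}\label{app:per}

\subsection{Proof of Lemma~\ref{lem:adm}}

Evenness follows by complex conjugation. In the definition of $\cE$, write $u=\chi+e^{\ri\alpha\cdot x}w$, where $\chi\in C_c^\infty(Y)$ equals $1$ on $D$, and $w$ is periodic and vanishes on $D$. The resulting quadratic functional of $w$ is analytic in $\alpha$. It is coercive, because $\int|(\nabla+\ri\alpha)w|^2\ge\int|\nabla|w||^2\ge c\int|w|^2$. Hence $\cE$ is analytic.

If $E$ is a regular value that is not admissible, analyticity shows that $F'+q\subset F_E$ for some component $F'$ of $F_E$ and some $q\ne0$.

For $\alpha\in[-\pi,\pi]^d$ and $\alpha$-quasi-periodic $u$, we have $\int_Y|\nabla u|^2\ge|\alpha|^2\int_Y|u|^2$. So $\cE(\alpha)\ge|\alpha|^2$, while $\cE(0)=0$. By the Morse lemma, $F_E$ is a small topological sphere when $E>0$ is small. No nonzero translation maps it into itself, so $E$ is admissible.

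Now let $D$ have the stated symmetries. It is shown in \cite{AFJQU} that reflection symmetry implies $\partial_i\cE>0$ for $0<\alpha_i<\pi$, whatever the other coordinates. Since $\cE$ is even in each coordinate, $\partial_i\cE$ vanishes exactly when $\alpha_i\in\{0,\pi\}$. In particular there are finitely many critical values. Let $E$ be a regular value, and let $F'+q\subset F_E$ as above.

Suppose that $\partial_i\cE$ does not vanish on $F'$. The projection of $F'$ along the $i$-th axis is then open and closed, hence onto. Monotonicity gives $\cE(\pi\mathbf e_l)<E<\cE(\pi\mathbf e_i)$ for $l\ne i$, which contradicts the permutation symmetry. So $\partial_i\cE(\alpha)=0$ for some $\alpha\in F'$. The tangent spaces of $F_E$ at $\alpha$ and $\alpha+q$ are parallel, so $\partial_i\cE(\alpha+q)=0$ as well. Hence $q_i\in\{0,\pi\}$ for every $i$.

For each of these finitely many $q\ne0$, the set $\{\cE(\cdot+q)=\cE\}$ is a compact analytic set that does not contain $0$. It is therefore a finite union of connected analytic submanifolds of dimension at most $d-1$. One of them meets $F'$ in positive surface measure, and $\cE\equiv E$ on it. This leaves finitely many values of $E$.\qed

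\subsection{Proof of Lemma~\ref{lem:per}}

Put $w=z+\lambda^2m$ and $\Gamma=\Im w=\gamma_0+\eta\asymp\lambda^2$. Let $g$ be the function on $\Z^d$ with Fourier transform $\hat g=(\cE-w)^{-1}$. Integrals over $\alpha$ are normalized. The kernel of $G^0$ is the periodization of $g$, and a shift of the contour gives $|g(x)|\le C\lambda^{-2}e^{-c\lambda^2|x|}$. Since $L\ge W^{-3}$, replacing $G^0$ by $g$ and $\Lambda$ by $\Z^d$ changes the quantities in (i) by $O(L^{-10})$, and $1-p(q)$ by $O(L^{-10}|q|^2)$. We may thus work with $g$. All estimates are uniform in $E\in I$ by compactness.

Let $\mathbf e$ be a unit vector. If $\mathbf e\cdot\nabla\cE$ vanished on a subset of $F_E$ of positive measure, it would vanish on a whole component. That component would be invariant under translation along $\mathbf e$, which admissibility forbids. Hence $\cD(q)\asymp|q|^2/\lambda^2$, and $F_E$ contains no flat piece.

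\medskip\noindent\emph{Proof of (i).}
The density of states is smooth near $I$. So $g(0)=m+O(\lambda^2)$, and $\sum_xg(x)^2=\int(\cE-w)^{-2}=O(1)$. The level sets $F_t$ with $t$ near $I$ are analytic and have no flat piece, so they are of finite type. The van der Corput estimate \cite[Ch.~VIII, \S3.2]{Stein} gives
\[
|\rho_x(t)|\le C(1+|x|)^{-2s},\qquad \rho_x(t)=\int_{F_t}e^{\ri\alpha\cdot x}d\varsigma_t ,
\]
for some $s\in(0,1)$, uniformly in $t$. Also $|\rho_x'(t)|\le C(1+|x|)$. By interpolation, a H\"older norm of $\rho_x$ is $O((1+|x|)^{-s})$. Up to a rapidly decaying term, $g(x)$ is the Cauchy integral at $w$ of $\rho_x$ times a smooth cutoff. This proves (i).

\medskip\noindent\emph{Proof of (iii).}
By Plancherel's theorem and the coarea formula,
\[
\sum_x(q\cdot x)^2|g(x)|^2=\int\frac{(q\cdot\nabla\cE)^2}{|\cE-w|^4}
=\frac{\pi}{2\Gamma^3}\int_{F_E}(q\cdot\nabla\cE)^2d\varsigma_E+O(|q|^2\Gamma^{-2}),
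\]
and likewise $\sum_x|x|^4|g(x)|^2\le C\Gamma^{-5}$. Expanding the cosine and using $\mu=\pi\nu+O(\lambda^2)$, we get
\[
\gamma_0(1-p(q))=\tfrac12(\gamma_0/\Gamma)^2\,\cD(q)+O\big(|q|^2+|q|^4/\lambda^6\big).
\]
This is (iii). It also gives the upper bound on $1-p$ in (ii).

\medskip\noindent\emph{Proof of (ii).}
We have $|p(q)|\le C\Gamma\int|\hat g(\alpha)\hat g(\alpha+q)|$. Consider sequences along which $W\to0$, $E$ and $q$ converge, and $|q|/\Gamma\to\infty$. We claim that $p(q)\to0$. Fix $K_0$, and let $Z$ be the set of $\alpha$ for which both $\cE(\alpha)$ and $\cE(\alpha+q)$ are within $K_0\Gamma$ of $\Re w$. By Cauchy--Schwarz, the complement of $Z$ contributes at most $CK_0^{-1/2}+o(1)$. The set $Z$ contributes at most $C|Z|/\Gamma$.

If the limit $q_*$ of $q$ is nonzero, the sets $Z$ accumulate only on $F_E\cap(F_E-q_*)$. If $q_*=0$, we may assume that $q/|q|\to\mathbf e$, and they accumulate only on $F_E\cap\{\mathbf e\cdot\nabla\cE=0\}$. Both sets are closed and have zero surface measure. So $|Z|/\Gamma\to0$ by the coarea formula. Letting $K_0\to\infty$ proves the claim, and with it the second statement of (ii).

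In particular $p(q)\le1/2$ for $|q|\ge K_{1/2}\lambda^2$. For smaller $q\ne0$, choose an integer $n$ with $K_{1/2}\lambda^2\le n|q|\le2K_{1/2}\lambda^2$. Since $1-\cos nt\le n^2(1-\cos t)$, we have $\frac12\le1-p(nq)\le n^2(1-p(q))$. This is the lower bound in (ii).\qed

\section{Reduction to the capacitance model}\label{app:red}

The following estimate is a form of the resolvent convergence studied in \cite{AMQ}. We include a proof, since we need it uniformly in $L$ and in the $M_n$.

\begin{lem}\label{lem:red}
Let $z$ be bounded and $\delta$ small. If $u$ solves \eqref{eq:pde} and $\phi_n$ is its mean on $D_n$, then
\[
|(\cC-zM)\phi-g|_2\le C\delta\big(|\phi|_2+|g|_2\big).
\]
\end{lem}

\begin{proof}
Write $\mathcal B=\bigcup_nD_n$ and $N_0=|\phi|_2+|g|_2$. Poincar\'e's inequality, applied in each cell, gives
\[
\|u\|_{L^2(\mathcal B)}\le C\big(|\phi|_2+\|\nabla u\|_{L^2(\mathcal B)}\big),\qquad
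\|u\|_{L^2(\Omega)}\le C\big(|\phi|_2+\|\nabla u\|_{L^2}\big).
\]
Testing \eqref{eq:pde} with $\bar u$ then yields $\|u\|_{H^1}\le CN_0$ for small $\delta$.

Extend each function $u-\phi_n$ from $D_n$ to a function supported in its cell, and let $v$ be the sum of the extensions. We can arrange that $\|v\|_{H^1}\le C\|\nabla u\|_{L^2(\mathcal B)}$. Testing with $\bar v$ gives $\delta^{-1}\|\nabla u\|_{L^2(\mathcal B)}^2\le CN_0\|v\|_{H^1}$, whence $\|v\|_{H^1}\le C\delta N_0$.

Now test with $U_{\phi'}$ for an arbitrary $\phi'$, noting that $\|U_{\phi'}\|_{H^1}\le C|\phi'|_2$. The function $u-U_\phi-v$ vanishes on $\mathcal B$, so its gradient is orthogonal to $\nabla U_{\phi'}$. We obtain
\[
\sum_n\big((\cC-zM)\phi-g\big)_n\phi'_n=O\big(\delta N_0|\phi'|_2\big),
\]
which is the assertion.
\end{proof}

\end{document}
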